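\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=2.2em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathfrak E}
\newcommand{\hh}{\mathfrak h}
\newcommand{\adm}{\operatorname{adm}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\refine}{\operatorname{refine}}
\newcommand{\norm}[1]{\lVert #1\rVert}
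\newcommand{\Sneiberg}{\v{S}ne\u{\i}berg}

\title[Instance optimal AFEM in $W^{1,p}$]{Instance optimality of adaptive finite element methods in $W^{1,p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 65N30, 65N50; Secondary 65N12, 46B70}
\keywords{adaptive finite element method, instance optimality, D\"orfler marking, Ritz stability, graded meshes}

\begin{document}

\begin{abstract}
We show that the adaptive finite element method for the Dirichlet Poisson problem, with residual indicators in $L^p$ and D\"orfler marking, is instance optimal in $W^{1,p}$: up to constant factors in total error and cardinality, each computed mesh is as good as the best bisection mesh.
This holds in every dimension, for every polynomial degree, for every marking fraction in $(0,1)$, and for every $p$ at which the continuous problem is well posed, provided that refinement keeps the meshes mildly graded.
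Discrete stability is not assumed. We prove it on graded meshes of arbitrary Lipschitz polyhedra.
For $p$ near $2$, and in particular in the energy norm, no grading is needed.
In general it cannot be omitted.
For each $p\ne2$ and each degree there is a newest-vertex bisection family on which the Ritz projection is unbounded in $W^{1,p}$, and for $p>2$ the adaptive method can diverge on this family.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain, let $1<p<\infty$, and let $f\in L^p(\Omega)$. Our subject is the adaptive solution of
\begin{equation}\label{eq:pde}
 -\Delta u=f\quad\hbox{in }\Omega,\qquad u=0\quad\hbox{on }\partial\Omega,
\end{equation}
when the error is measured in $W^{1,p}$. The algorithm computes Galerkin solutions with Lagrange elements of fixed degree, evaluates residual indicators in $L^p$, marks a fraction $\theta$ of the estimator by D\"orfler's rule \cite{Doe}, and bisects. We ask for which $p$ and $\theta$ it is optimal, and in how strong a sense.

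For $p=2$ and small $\theta$, optimal algebraic rates are classical \cite{St07,CKNS,CFPP}. Diening and Storn \cite{DSt} recently extended them to all $\theta<1$. The stronger property of instance optimality, which compares each computed mesh with all meshes of proportional size, was proved by Diening, Kreuzer, and Stevenson \cite{DKS} for a modified maximum marking in two dimensions; see \cite{IP} for higher degrees and \cite{YLi} for optimal rates with the unmodified maximum marking. We know of no proof of instance optimality for D\"orfler marking, even at $p=2$.

For $p\ne2$, Gantumur \cite{G} proved linear convergence and, for small $\theta$, optimal rates. He assumes that the Ritz projection is uniformly stable in $W^{1,p}$ on the refinement family, verifies this for $p$ near $2$, and leaves the remaining exponents open. Stability for all $p$ is known on convex domains when the meshes are quasi-uniform \cite{RS,DRS} or have a prescribed corner grading \cite{HLi}. For mildly graded meshes of convex polygons and polyhedra, it follows by interpolation and duality from the $W^{1,\infty}$ estimate of Demlow, Leykekhman, Schatz, and Wahlbin \cite{DLSW}.

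In this paper we remove the restrictions on $p$ and $\theta$ and strengthen the conclusion. Suppose only that \eqref{eq:pde} is well posed in $W^{1,p}_0(\Omega)$, and let the refinement routine maintain a mild grading, as proposed by Demlow and Stevenson \cite{DeSt} for $L^2$ errors. For every $0<\theta<1$ we prove that the computed meshes $T_\ell$ satisfy
\begin{equation}\label{eq:intro}
 \E(T_\ell)\le C\,b(U)
 \qquad\text{whenever}\qquad
 C(\#U-\#T_0)<\#T_{\ell+1}-\#T_0
\end{equation}
(Theorem~\ref{thm:main}). Here $\E$ is the $p$th power of the error plus data oscillation, and $b(U)$ is the corresponding quantity for the best discontinuous piecewise polynomial on $U$. The competitor $U$ is any bisection partition, not necessarily graded or conforming, and $C$ does not depend on $f$. For $p$ near $2$, the estimate holds for the standard algorithm without grading.

One would like to drop the grading for every $p$, and we show that this is impossible (Theorem~\ref{thm:counter}). For each $p\ne2$ and each degree, there is an initial mesh of six triangles on a convex domain for which discrete stability and uniform linear convergence both fail. If $p>2$, the error of an admissible run grows exponentially.

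The proof of \eqref{eq:intro} has three parts. First, a stable Ritz projection remains stable with a small amount of extra smoothness. Consequently the estimator is concentrated on few elements whenever the local best approximation errors are. This step adapts to $W^{1,p}$ the argument of \cite{DSt}. Second, the same smoothness gain at $p=2$ makes the jumps of a discrete solution small on balls that contain many elements, and continuous well-posedness turns this into discrete stability at $p$. Third, we charge the elements marked at level $\ell$ to the simplices that are bisected both in $U$ and during the next $m$ steps, with $m$ fixed. No simplex is charged more than $m$ times.

Section~\ref{sec:setting} describes the method and recalls what we use from \cite{G}. Stability is studied in Sections~\ref{sec:frac} and~\ref{sec:graded}, concentration in Section~\ref{sec:conc}, and optimality in Section~\ref{sec:opt}. Section~\ref{sec:counter} contains the counterexample. The cost of maintaining the grading is bounded in Appendix~\ref{app:closure}.

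\section{The problem and its adaptive discretization}\label{sec:setting}

This section introduces the single hypothesis on the continuous problem, the graded meshes, and the adaptive loop. Unless stated otherwise, constants hidden in $\lesssim$ and $\simeq$ depend only on $\Omega$, the initial mesh, the polynomial degree, and the exponents involved.

\subsection{Continuous problem}
We write $\norm\cdot_{q,D}$ for the norm of $L^q(D)$ and omit $D$ when $D=\Omega$. Functions on $\Omega$ are extended by zero. Put $X_q=W^{1,q}_0(\Omega)$, $q'=q/(q-1)$, and $a(v,w)=\int_\Omega\nabla v\cdot\nabla w$.

\begin{assumption}[Well-posedness]\label{ass}
The map $v\mapsto a(v,\cdot)$ is an isomorphism from $X_p$ onto $X_{p'}^*$.
\end{assumption}

By duality, the assumption holds at $p$ if and only if it holds at $p'$. It is always satisfied for $3/2\le p\le3$, and for $4/3\le p\le4$ if $d=2$ \cite[Theorem~0.5]{JK}. On convex domains it holds for all $1<p<\infty$ \cite{Fr}. We denote by $u\in X_p$ the solution of \eqref{eq:pde}.

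\subsection{Graded bisection}
Let $T_0$ be a conforming triangulation whose labels satisfy the matching condition of \cite{St08}, and let $[T_0]$ consist of all partitions obtained from it by finitely many newest-vertex bisections. A simplex is \emph{bisected in} $U\in[T_0]$ if it is a proper ancestor of an element of $U$. There are exactly $\#U-\#T_0$ such simplices. For a simplex $\tau$ of generation $g$, put $h_\tau=|\tau|^{1/d}$ and $\lambda_\tau=2^{-g/d}$, so that $h_\tau\simeq\lambda_\tau\simeq\diam\tau$.

Let $\adm_\infty$ be the set of conforming partitions in $[T_0]$. For $0<\mu<\infty$, let $\adm_\mu$ consist of those $T\in\adm_\infty$ with
\begin{equation}\label{eq:grading}
 \lambda_{\tau'}\le2^{1/d}\lambda_\tau+\mu\dist(\tau,\tau')\qquad(\tau,\tau'\in T).
\end{equation}
Given $M\subset T\in\adm_\mu$, the routine $\refine_\mu(T,M)$ first bisects the elements of $M$. If $\mu<\infty$, then as long as some pair violates \eqref{eq:grading}, it bisects the larger element $\tau'$ of such a pair. Every bisection is followed by the usual conforming closure.

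\begin{proposition}[Closure estimate]\label{prop:closure}
For $0<\mu\le\infty$, the routine terminates with a mesh in $\adm_\mu$. There is $C_{\rm cls}=C_{\rm cls}(T_0,\mu)$ such that every sequence $T_{j+1}=\refine_\mu(T_j,M_j)$ starting at $T_0$ satisfies
\begin{equation}\label{eq:closure}
 \#T_\ell-\#T_0\le C_{\rm cls}\sum_{j<\ell}\#M_j .
\end{equation}
\end{proposition}

For $\mu=\infty$ this is the theorem of \cite{BDD,St08}. Graded families with this property go back to \cite{DeSt}. Appendix~\ref{app:closure} proves it for the version defined above.

\subsection{Finite element spaces}
Fix $r\ge1$. For conforming $T$, let $V_T\subset H^1_0(\Omega)$ be the Lagrange space of degree $r$. For a vector field $G\in L^1(\Omega)^d$, define $S_TG\in V_T$ by
\[
 a(S_TG,w)=\int_\Omega G\cdot\nabla w\qquad(w\in V_T).
\]
The Ritz projection of $v$ is $S_T\nabla v$, and the Galerkin solution is $u_T=S_T\nabla u$. Let $K_q(T)$ be the norm of $G\mapsto\nabla S_TG$ on $L^q(\Omega)^d$. By Hahn--Banach, it is the best constant in the discrete inf-sup condition
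\[
 \norm{\nabla v}_q\le K_q(T)\sup_{0\ne w\in V_T}\frac{|a(v,w)|}{\norm{\nabla w}_{q'}}\qquad(v\in V_T).
\]
We have $K_2(T)\le1$ and, by symmetry, $K_q(T)=K_{q'}(T)$. Under Assumption~\ref{ass}, $K_p(T)$ is comparable to the norm of the Ritz projection on $X_p$ \cite[Lemma~2.5]{G}. Replacing $G$ by its elementwise $L^2$ projection onto $\PP_{r-1}^d$ does not change $S_TG$ and increases each $\norm G_{q,\tau}$ by at most a constant factor. We may therefore take $G$ piecewise polynomial when convenient.

We use the projector $I_T:L^1(\Omega)\to V_T$ of \cite[Lemma~2.8]{G}, whose interior nodal values are moments over adjacent elements. For $k=0,1,2$, $1<q<\infty$, and $v\in W^{k,q}_0(\Omega)$, it satisfies
\begin{equation}\label{eq:I}
 \sum_{i=0}^kh_\tau^{i-k}\norm{D^i(v-I_Tv)}_{q,\tau}\lesssim\norm{D^kv}_{q,\tilde\omega_\tau},
\end{equation}
where the patches $\tilde\omega_\tau$ have bounded overlap. The cases $k=0,1$ are proved there, through the bound $\norm{I_Tv}_{q,\tau}\lesssim\norm v_{q,\tilde\omega_\tau}$. The case $k=2$ follows from the same bound and inverse estimates. Indeed, if $\tau$ has no boundary node, then $I_T$ reproduces affine functions on $\tau$, and we apply Poincar\'e's inequality twice. Otherwise $v$ and $\nabla v$ vanish on a boundary face of the patch, and we apply Friedrichs' inequality twice.

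\subsection{Estimator and algorithm}
For $v\in V_T$, let $J_e(v)$ be the jump of the normal derivative across an interior face $e$. Summing over the interior faces of $\tau$, we define
\begin{align*}
 \eta_T(\tau,v)&=h_\tau^p\norm{f+\Delta v}_{p,\tau}^p+h_\tau\sum_e\norm{J_e(v)}_{p,e}^p,\\
 j_q(\tau,v)&=\Big(h_\tau^q\norm{\Delta v}_{q,\tau}^q+h_\tau\sum_e\norm{J_e(v)}_{q,e}^q\Big)^{1/q}.
\end{align*}
Let $\omega_\tau$ be the union of $\tau$ and its face neighbors. Inverse estimates and scaling give
\begin{equation}\label{eq:j}
 j_q(\tau,v)\lesssim\inf_{c\in\R^d}\norm{\nabla v-c}_{q,\omega_\tau},
 \qquad j_q(\tau,v)\simeq h_\tau^{d/q-d/p}j_p(\tau,v).
\end{equation}
For any simplex $\tau$, the oscillation and the local best error are
\[
 \osc(\tau)=h_\tau^p\inf_{g\in\PP_{r-1}}\norm{f-g}_{p,\tau}^p,\qquad
 b(\tau)=\inf_{P\in\PP_r}\norm{\nabla(u-P)}_{p,\tau}^p+\osc(\tau).
\]
The quantities $\eta_T$, $\osc$, and $b$ are extended to sets of elements by summation. We abbreviate $\eta_T(Q)=\eta_T(Q,u_T)$ and $\eta_T=\eta_T(T)$, and we put
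\[
 \E(T)=\norm{\nabla(u-u_T)}_p^p+\osc(T).
\]
Clearly $b(T)\le\E(T)$. If a set $Q$ consists of nonoverlapping simplices contained in $\sigma$, then
\begin{equation}\label{eq:subadd}
 b(Q)\le b(\sigma).
\end{equation}

Fix $0<\theta<1$, $C_{\rm mark}\ge1$, and $0<\mu\le\infty$. At level $\ell\ge0$ the algorithm computes $u_\ell=u_{T_\ell}$ and $\eta_\ell=\eta_{T_\ell}$. It selects $M_\ell\subset T_\ell$ with
\begin{equation}\label{eq:mark}
 \eta_{T_\ell}(M_\ell)\ge\theta\eta_\ell,
\end{equation}
whose cardinality is at most $C_{\rm mark}$ times the smallest possible, and sets $T_{\ell+1}=\refine_\mu(T_\ell,M_\ell)$. If $\eta_\ell=0$, the sequence becomes stationary.

\begin{theorem}[{\cite[Theorems~5.1, 5.2, and~7.3]{G}}]\label{thm:known}
Let Assumption~\ref{ass} hold. For all $T\in\adm_\infty$, $\tau\in T$, and $v\in V_T$, we have
\begin{equation}\label{eq:eff}
 \eta_T\simeq\E(T),\qquad
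 \eta_T(\tau,v)\lesssim\norm{\nabla(u-v)}_{p,\omega_\tau}^p+\sum_{\tau'\subset\omega_\tau}\osc(\tau').
\end{equation}
If $K_p(T_\ell)\le K$ for all computed meshes, then
\begin{equation}\label{eq:linear}
 \eta_{\ell+m}\le C_{\rm lin}q_{\rm lin}^m\eta_\ell\qquad(\ell,m\ge0),
\end{equation}
where $C_{\rm lin}\ge1$ and $0<q_{\rm lin}<1$ depend in addition on $K$ and $\theta$, but not on $f$.
\end{theorem}

The local bound in \eqref{eq:eff} is stated in \cite{G} for $v=u_T$. Its proof by bubble functions does not use the Galerkin equations and applies to every $v$.

\section{Uniform stability under changes of smoothness}\label{sec:frac}

We show that stability in $W^{1,p}$ persists in nearby spaces of fractional order. Around $p=2$ this is due to Diening and Storn \cite{DSt}. We work with Bessel potential spaces because this scale passes through $W^{1,p}$ for every $p$. This section and the next use only conformity and shape regularity of $T$.

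Let $H^{t,q}$ be the Bessel potential space on $\R^d$, and let $\tilde H^{t,q}$ be the subspace of functions supported in $\bar\Omega$. Thus $\tilde H^{k,q}=W^{k,q}_0(\Omega)$ for integers $k\ge0$. On a bounded Lipschitz domain, complex interpolation gives
\begin{equation}\label{eq:scale}
 [\tilde H^{t_0,q_0},\tilde H^{t_1,q_1}]_\vartheta=\tilde H^{t,q},\qquad
 \Big(t,\frac1q\Big)=(1-\vartheta)\Big(t_0,\frac1{q_0}\Big)+\vartheta\Big(t_1,\frac1{q_1}\Big),
\end{equation}
for $t_i\ge0$ and $1<q_i<\infty$. The same holds for the spaces of restrictions to the domain, and the two scales coincide for $0\le t<1/q$; see \cite[Section~2]{JK} and \cite{Tr02}. Spaces are complexified for interpolation, which affects only constants.

\begin{lemma}[Fractional estimates]\label{lem:frac}
Let $1<q<\infty$ and $0\le s<1/q$. The following hold uniformly in $T$.
\begin{enumerate}
\item If $g$ is piecewise in $\PP_r$, then $\norm g_{H^{s,q}}^q\lesssim\sum_\tau h_\tau^{-sq}\norm g_{q,\tau}^q$.
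\item If $v\in V_T$, then $\sum_\tau h_\tau^{-sq}j_q(\tau,v)^q\lesssim\norm v_{H^{1+s,q}}^q$.
\item The projector $I_T$ is bounded on $\tilde H^{1-s,q}$ and on $\tilde H^{1+s,q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat g_\tau$ be the pullback of $g|_\tau$ to the reference simplex $\hat\tau$. For $0\le t\le1$, define a space $Z^t$ by
\[
 \norm g_{Z^t}^q=\sum_{\tau\in T}h_\tau^{d-tq}\norm{\hat g_\tau}_{H^{t,q}(\hat\tau)}^q,
\]
and let $Z^1_0\subset Z^1$ be the subspace where every $\hat g_\tau$ has zero trace. Complex interpolation commutes isometrically with $\ell^q$-sums \cite[Section~1.18.1]{Tr78}. Since $s<1/q$, the facts above, applied on $\hat\tau$, give
$[Z^0,Z^1]_s\simeq Z^s\simeq[Z^0,Z^1_0]_s$ uniformly in $T$. The embeddings $Z^0\subset H^{0,q}$ and $Z_0^1\subset H^{1,q}$ are uniformly bounded, so
\begin{equation}\label{eq:Z}
 \norm g_{H^{s,q}}\lesssim\norm g_{Z^s}.
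\end{equation}
Equivalence of norms on $\PP_r(\hat\tau)$ now gives (i).

For (ii), let $g_\tau$ be the mean of $g$ on $\tau$. The bound
$\sum_\tau h_\tau^{-tq}\norm{g-g_\tau}_{q,\omega_\tau}^q\lesssim\norm g_{H^{t,q}}^q$
holds for $t=0$, and for $t=1$ by Poincar\'e's inequality. Hence it holds for $t=s$. Take $g=\nabla v$ and use \eqref{eq:j}.

By \eqref{eq:I}, $I_T$ is bounded on $\tilde H^{0,q}$ and $\tilde H^{1,q}$, hence on $\tilde H^{1-s,q}$. Also by \eqref{eq:I}, the map $v\mapsto\nabla(v-I_Tv)$ is bounded from $\tilde H^{1,q}$ to $Z^0$ and from $\tilde H^{2,q}$ to $Z^1$. Interpolation and \eqref{eq:Z} give $\norm{\nabla(v-I_Tv)}_{H^{s,q}}\lesssim\norm v_{H^{1+s,q}}$. Together with the $L^q$ bound, this proves (iii).
\end{proof}

We apply \Sneiberg's theorem \cite{Sn} in the quantitative form of \cite[Theorem~A.1]{ABES}. Suppose that a linear map between two interpolation couples has norm at most $M$ at the endpoints and has an inverse of norm at most $B$ at $\vartheta=\frac12$. Then it has an inverse of norm at most $8B$ for $|\vartheta-\frac12|\le c/(1+MB)$, where $c>0$ is absolute.

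\begin{proposition}[Gain of smoothness]\label{prop:gain}
Let $1<p<\infty$, $\beta\ge0$, and $K\ge1$. There are $s>0$ and $C<\infty$ with the following property. The exponent defined by $1/q=1/p+\beta s$ satisfies $s<1/q<1$, and whenever $K_p(T)\le K$, we have
\[
 \norm v_{H^{1+s,q}}\le C\sup_{0\ne w\in V_T}\frac{|a(v,w)|}{\norm w_{H^{1-s,q'}}}\qquad(v\in V_T).
\]
\end{proposition}

\begin{proof}
Put $1/q(s)=1/p+\beta s$. Choose $s_1>0$ so that $|s|<\min\{1/q(s),1-1/q(s)\}$ for $|s|\le s_1$. Let $E_s$ and $F_s$ be $V_T$ with the norms of $H^{1+s,q(s)}$ and $H^{1-s,q(s)'}$, respectively. By Lemma~\ref{lem:frac}(iii), the four endpoint spaces are retracts of the ambient ones through the same uniformly bounded projector. Hence \eqref{eq:scale} and duality give
\[
 [E_{-s_1},E_{s_1}]_\vartheta\simeq E_s,\qquad
 [F_{-s_1}^*,F_{s_1}^*]_\vartheta\simeq F_s^*,\qquad s=(2\vartheta-1)s_1,
\]
with constants independent of $T$. We have
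\[
 |a(v,w)|\le\norm{\nabla v}_{H^{s,q}}\norm{\nabla w}_{H^{-s,q'}}\lesssim\norm v_{H^{1+s,q}}\norm w_{H^{1-s,q'}},
\]
so $v\mapsto a(v,\cdot)$ is uniformly bounded from $E_{\pm s_1}$ to $F_{\pm s_1}^*$. At $s=0$ its inverse has norm $\lesssim K$. \Sneiberg's theorem gives a uniform inverse bound at some $s>0$ independent of $T$.
\end{proof}

For $\beta=1/d$, the powers of the mesh size cancel.

\begin{corollary}[Summability of the jumps]\label{cor:lq}
For each $K$ there are $q\in(1,p)$ and $C<\infty$ such that $K_p(T)\le K$ implies
\[
 \sum_{\tau\in T}j_p(\tau,S_TG)^q\le C\sum_{\tau\in T}\norm G_{p,\tau}^q\qquad(G\in L^p(\Omega)^d).
\]
\end{corollary}

\begin{proof}
Take $\beta=1/d$, so that $d/q-d/p=s$. We may assume that $G$ is piecewise polynomial, and then $h_\tau^{-s}\norm G_{q,\tau}\simeq\norm G_{p,\tau}$. By \eqref{eq:j}, Lemma~\ref{lem:frac}(ii), Proposition~\ref{prop:gain}, and Lemma~\ref{lem:frac}(i), in this order,
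\[
 \sum_\tau j_p(\tau,S_TG)^q\lesssim\norm{S_TG}_{H^{1+s,q}}^q\lesssim\norm G_{H^{s,q}}^q\lesssim\sum_\tau\norm G_{p,\tau}^q.\qedhere
\]
\end{proof}

\section{Discrete stability on graded meshes}\label{sec:graded}

We now prove discrete stability in the whole range of Assumption~\ref{ass}. A \emph{mesh function} for $T$ is a Lipschitz function $\hh:\R^d\to(0,\infty)$ with $c_0^{-1}h_\tau\le\hh\le c_0h_\tau$ on each $\tau\in T$. For $T\in\adm_\mu$ with $\mu<\infty$, the function
\[
 \hh(x)=\min_{\tau\in T}\big(2^{1/d}\lambda_\tau+\mu\dist(x,\tau)\big)
\]
is $\mu$-Lipschitz, and \eqref{eq:grading} gives $\lambda_\tau\le\hh\le2^{1/d}\lambda_\tau$ on $\tau$. So it is a mesh function, with $c_0$ independent of $\mu$.

\begin{theorem}[Stability in the full range]\label{thm:stable}
Let Assumption~\ref{ass} hold. There are $\mu_0>0$ and $K<\infty$, depending only on $\Omega$, $p$, $r$, $c_0$, and shape regularity, such that $K_p(T)\le K$ for every conforming $T$ that has a $\mu_0$-Lipschitz mesh function. In particular, $K_p(T)\le K$ for all $T\in\adm_\mu$ with $\mu\le\mu_0$.
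\end{theorem}

The proof combines cutoff arguments in the manner of Nitsche and Schatz \cite{NS} with $L^2$ averages over an intermediate scale, a device familiar from homogenization \cite{Sh}. Let $L$ be a large parameter, and suppose that $\hh$ is Lipschitz with constant $1/(20L)$. For $x\in\bar\Omega$, put $\rho=L\hh(x)$ and $B=B(x,\rho)$. Every element meeting $10B$ has diameter $\simeq\rho/L$, and we take $L$ large enough that this diameter is at most $\rho/3$. Hidden constants in this section are independent of $L$. Fix the number $s\in(0,\frac12)$ that Proposition~\ref{prop:gain} gives for the exponent $2$, with $\beta=0$ and $K=1$.

\begin{lemma}[Local splitting]\label{lem:split}
Let $G\in L^2(\Omega)^d$ and $y=S_TG$. There are $y_1,y_2\in V_T$ such that $\nabla y=\nabla y_1+\nabla y_2$ on $2B$ and
\[
 \rho^s\norm{y_1}_{H^{1+s,2}}\lesssim\norm{\nabla y}_{2,10B},\qquad
 \norm{\nabla y_2}_2\lesssim L^{-1}\norm{\nabla y}_{2,10B}+\norm G_{2,10B}.
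\]
\end{lemma}

\begin{proof}
If $5B\subset\Omega$, let $\tilde w$ be $w$ minus its mean over $5B$. Otherwise put $\tilde w=w$. In the second case the complement of $\Omega$ occupies a fixed fraction of $10B$. In both cases, therefore,
\begin{equation}\label{eq:poincare}
 \norm{\tilde w}_{2,5B}\lesssim\rho\norm{\nabla w}_{2,10B}\qquad(w\in H^1_0(\Omega)).
\end{equation}
Interpolation with $\norm{\tilde w}_{2,5B}\le\norm w_2$ gives
\begin{equation}\label{eq:poincare-s}
 \norm{\tilde w}_{2,5B}\lesssim\rho^{1-s}\norm w_{H^{1-s,2}}.
\end{equation}

Choose $\chi\in C_c^\infty(4B)$ with $\chi=1$ on $3B$ and $|D^k\chi|\lesssim\rho^{-k}$ for $k\le r+1$, and let $\Pi$ denote Lagrange interpolation. For $w\in V_T$, the function $\Pi(\chi\tilde w)$ belongs to $V_T$ and is supported in $5B$. Since $D^{r+1}\tilde w=0$ on each element, Leibniz' rule and inverse estimates give
\[
 \norm{\nabla(\chi\tilde w-\Pi(\chi\tilde w))}_{2,\tau}
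 \lesssim h_\tau\rho^{-1}\norm{\nabla w}_{2,\tau}+h_\tau\rho^{-2}\norm{\tilde w}_{2,\tau}.
\]
Summing and using \eqref{eq:poincare}, we obtain
\begin{equation}\label{eq:super}
 \norm{\nabla(\chi\tilde w-\Pi(\chi\tilde w))}_2\lesssim L^{-1}\norm{\nabla w}_{2,10B}.
\end{equation}

Put $y_B=\Pi(\chi\tilde y)$, so that $\nabla y_B=\nabla y$ on $2B$. The product rule and one integration by parts show that
\[
 a(\chi\tilde y,w)-a(y,\chi\tilde w)
 =-\int_\Omega(2\nabla\chi\cdot\nabla y+\tilde y\Delta\chi)\,\tilde w=:F_1(w).
\]
Testing the equation for $y$ with $\Pi(\chi\tilde w)$, we get $a(y_B,w)=F_1(w)+F_2(w)$ for $w\in V_T$, where
\[
 F_2(w)=a(y_B-\chi\tilde y,w)+a\big(y,\chi\tilde w-\Pi(\chi\tilde w)\big)+\int_\Omega G\cdot\nabla\Pi(\chi\tilde w).
\]
By \eqref{eq:poincare}--\eqref{eq:super},
\begin{align*}
 |F_1(w)|&\lesssim\rho^{-s}\norm{\nabla y}_{2,10B}\norm w_{H^{1-s,2}},\\
 |F_2(w)|&\lesssim\big(L^{-1}\norm{\nabla y}_{2,10B}+\norm G_{2,10B}\big)\norm{\nabla w}_2.
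\end{align*}
Define $y_i\in V_T$ by $a(y_i,w)=F_i(w)$ for $w\in V_T$. Then $y_B=y_1+y_2$. Proposition~\ref{prop:gain} bounds $y_1$, and the energy estimate bounds $y_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By symmetry we may assume $1<p\le2$. Let $G$ be piecewise polynomial and $y=S_TG$. We must show that $\norm{\nabla y}_p\le K\norm G_p$.

Choose a maximal family of points $x_i\in\bar\Omega$ for which the balls $B(x_i,\rho_i/4)$ are disjoint, where $\rho_i=L\hh(x_i)$. Since $L\hh$ is $\frac1{20}$-Lipschitz, the finitely many balls $B_i=B(x_i,\rho_i)$ cover $\bar\Omega$. Moreover, $10B_i\cap10B_k\ne\emptyset$ implies $\rho_i\le3\rho_k$, so each $10B_i$ meets a bounded number of the others. Put $\nu=d/p-d/2\ge0$ and
\[
 [g]=\Big(\sum_i\rho_i^{\nu p}\norm g_{2,B_i}^p\Big)^{1/p}.
\]
For $g$ supported in $\bar\Omega$, replacing $B_i$ by $10B_i$ changes $[g]$ by at most a constant factor. Elementwise inverse estimates and the inclusion $\ell^p\subset\ell^2$ give
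\begin{equation}\label{eq:G}
 [G]\lesssim L^\nu\norm G_p.
\end{equation}

We first bound $[\nabla y]$. Let $B=B_i$, $\rho=\rho_i$, and $0<\epsilon<1$, and let $\varphi$ be a standard mollifier of radius $\epsilon\rho$. Young's inequality gives $\norm{\varphi*\nabla y}_{2,B}\lesssim(\epsilon\rho)^{-\nu}\norm{\nabla y}_{p,2B}$. By Lemma~\ref{lem:split},
\begin{align*}
 \norm{\nabla y-\varphi*\nabla y}_{2,B}
 &\lesssim(\epsilon\rho)^s\norm{y_1}_{H^{1+s,2}}+\norm{\nabla y_2}_2\\
 &\lesssim(\epsilon^s+L^{-1})\norm{\nabla y}_{2,10B}+\norm G_{2,10B}.
\end{align*}
Multiplying by $\rho^\nu$ and summing $p$th powers, we get
\[
 [\nabla y]\lesssim\epsilon^{-\nu}\norm{\nabla y}_p+(\epsilon^s+L^{-1})[\nabla y]+[G].
\]
We fix $\epsilon$ small. For all sufficiently large $L$, it follows that
\begin{equation}\label{eq:step1}
 [\nabla y]\lesssim\norm{\nabla y}_p+[G].
\end{equation}

Next we bound the jumps. If $\tau$ meets $B$, then $\omega_\tau\subset2B$, and so $j_2(\tau,y)=j_2(\tau,y_1+y_2)$. By Lemma~\ref{lem:frac}(ii), \eqref{eq:j}, and Lemma~\ref{lem:split},
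\begin{align*}
 \Big(\sum_{\tau\cap B\ne\emptyset}j_2(\tau,y)^2\Big)^{1/2}
 &\lesssim(\rho/L)^s\norm{y_1}_{H^{1+s,2}}+\norm{\nabla y_2}_2\\
 &\lesssim L^{-s}\norm{\nabla y}_{2,10B}+\norm G_{2,10B}.
\end{align*}
Since $j_p(\tau,y)^p\simeq|\tau|^{1-p/2}j_2(\tau,y)^p$, H\"older's inequality bounds the corresponding $\ell^p$-sum of the $j_p(\tau,y)$ by a constant times $\rho^\nu$ times the left side. Summation over the balls gives
\begin{equation}\label{eq:step2}
 \Big(\sum_{\tau\in T}j_p(\tau,y)^p\Big)^{1/p}\lesssim L^{-s}[\nabla y]+[G].
\end{equation}

Finally, for $w\in X_{p'}$ we have $a(y,w)=\int_\Omega G\cdot\nabla I_Tw+a(y,w-I_Tw)$. Integrate the last term by parts on each element, and use \eqref{eq:I} and the scaled trace inequality. Assumption~\ref{ass} then yields
\[
 \norm{\nabla y}_p\lesssim\norm G_p+\Big(\sum_{\tau\in T}j_p(\tau,y)^p\Big)^{1/p}
 \lesssim L^\nu\norm G_p+L^{-s}\norm{\nabla y}_p,
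\]
where the second step uses \eqref{eq:G}--\eqref{eq:step2}. We fix $L$ large enough to absorb the last term and set $\mu_0=1/(20L)$.
\end{proof}

\begin{remark}[The range is sharp]
Suppose that $K_p(T)$ is bounded on $\adm_\mu$ for some $\mu$. This family contains all uniform refinements. For any load in $X_{p'}^*$, the Galerkin solutions on these meshes are bounded in $X_p$, and a weak limit solves the continuous problem. The same argument at $p'$ gives uniqueness. Thus Assumption~\ref{ass} is necessary for the conclusion of Theorem~\ref{thm:stable}.
\end{remark}

\section{Concentration of the estimator}\label{sec:conc}

The indicators depend on $u$ globally, whereas $b(\tau)$ depends only on $u|_\tau$. We show that if $b$ is small outside a set $R$, then the estimator is small outside a set of proportional size. The first lemma is the $L^p$ form of Veeser's localization of best errors \cite{Ve}.

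\begin{lemma}[Localization]\label{lem:local}
For $T\in\adm_\infty$ there is $v\in V_T$ such that
\[
 \norm{\nabla(u-v)}_{p,\tau}^p\lesssim\sum_{\tau'\cap\tau\ne\emptyset}b(\tau')\qquad(\tau\in T).
\]
\end{lemma}

\begin{proof}
Let $P_\tau\in\PP_r$ minimize $e_\tau=\norm{\nabla(u-P_\tau)}_{p,\tau}$ and have the same mean as $u$ on $\tau$. The trace and Poincar\'e inequalities give $\norm{u-P_\tau}_{p,\partial\tau}\lesssim h_\tau^{1-1/p}e_\tau$. Hence $|P_\tau-P_{\tau'}|\lesssim h_\tau^{1-d/p}(e_\tau+e_{\tau'})$ on a common face of $\tau$ and $\tau'$, and $|P_\tau|\lesssim h_\tau^{1-d/p}e_\tau$ on a boundary face of $\tau$.

At each interior Lagrange node $z$, put $v(z)=P_\sigma(z)$ for some element $\sigma\ni z$, and put $v(z)=0$ at boundary nodes. Since $\Omega$ is Lipschitz, the elements containing $z$ are connected through faces containing $z$. If $z\in\partial\Omega$, one of them has a boundary face containing $z$. Therefore $|v(z)-P_\tau(z)|\lesssim h_\tau^{1-d/p}\sum_{\tau'\ni z}e_{\tau'}$ at every node of $\tau$. Scaling gives $\norm{\nabla(v-P_\tau)}_{p,\tau}\lesssim\sum_{\tau'\cap\tau\ne\emptyset}e_{\tau'}$, which proves the assertion.
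\end{proof}

The next statement is a variant of the estimator concentration of \cite{DSt}. It involves only one mesh.

\begin{proposition}[Concentration]\label{prop:conc}
Let Assumption~\ref{ass} hold and let $K\ge1$. There are $\gamma>0$ and $C_1<\infty$ with the following property. If $T\in\adm_\infty$, $K_p(T)\le K$, $R\subset T$, and $n\ge1$ is an integer, then there is $Q\subset T$ with
\[
 \#Q\le C_1n\,\#R,\qquad
 \eta_T(T\setminus Q)\le C_1\big(b(T\setminus R)+n^{-\gamma}b(T)\big).
\]
\end{proposition}

\begin{proof}
Let $R_1$ consist of the elements that meet an element of $R$, and let $R_2$ consist of those that meet an element of $R_1$. Then $\#R_1\le\#R_2\lesssim\#R$. Take $v$ from Lemma~\ref{lem:local} and write $\nabla(u-v)=G_1+G_2$, where $G_1$ is the restriction to the elements of $R_1$. With $y_i=S_TG_i$, we have $u_T=v+y_1+y_2$, and hence
\begin{equation}\label{eq:three}
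 \eta_T(\tau)^{1/p}\le\eta_T(\tau,v)^{1/p}+j_p(\tau,y_1)+j_p(\tau,y_2).
\end{equation}
Lemma~\ref{lem:local} gives $\norm{G_1}_p^p\lesssim b(T)$ and $\norm{G_2}_p^p\lesssim b(T\setminus R)$. If $\tau\notin R_2$, then $\omega_\tau$ contains no element of $R_1$. Thus \eqref{eq:eff}, \eqref{eq:j}, and stability imply
\[
 \eta_T(T\setminus R_2,v)+\sum_{\tau\in T}j_p(\tau,y_2)^p\lesssim b(T\setminus R).
\]

If $R$ is empty, then $y_1=0$ and we take $Q=\emptyset$. Otherwise put $N=\#R_1$. By Corollary~\ref{cor:lq} and H\"older's inequality,
\[
 A^q:=\sum_{\tau\in T}j_p(\tau,y_1)^q\lesssim N^{1-q/p}\norm{G_1}_p^q .
\]
Let $Q'$ consist of the $nN$ elements with the largest values of $j_p(\tau,y_1)$, or of all elements if there are fewer. Outside $Q'$ these values are at most $A(nN)^{-1/q}$, so
\[
 \sum_{\tau\notin Q'}j_p(\tau,y_1)^p\le(nN)^{1-p/q}A^p\lesssim n^{1-p/q}b(T).
\]
In view of \eqref{eq:three}, the assertion holds with $Q=R_2\cup Q'$ and $\gamma=p/q-1$.
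\end{proof}

\section{Instance optimality}\label{sec:opt}

We now count the marked elements. The first theorem needs stability only on the meshes that the algorithm produces.

\begin{theorem}[Optimality along a stable sequence]\label{thm:instance}
Let Assumption~\ref{ass} hold, let $0<\theta<1$ and $0<\mu\le\infty$, and suppose that $K_p(T_\ell)\le K$ for all $\ell$. There is a constant $C$, depending only on $\Omega$, $T_0$, $r$, $p$, $\theta$, $\mu$, $C_{\rm mark}$, and $K$, such that for all $k\ge0$ and $U\in[T_0]$,
\begin{equation}\label{eq:instance}
 C(\#U-\#T_0)<\#T_{k+1}-\#T_0\qquad\Longrightarrow\qquad\E(T_k)\le C\,b(U).
\end{equation}
\end{theorem}

\begin{proof}
We will choose integers $m,n\ge1$ and a number $\Lambda>0$. Suppose that $\eta_k>\Lambda b(U)$. By \eqref{eq:linear}, we then have $b(U)\le C_{\rm lin}\Lambda^{-1}\eta_\ell$ for all $\ell\le k$. For these levels, define
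\[
 R_\ell=\{\tau\in T_\ell\setminus T_{\ell+m}:\ \tau\text{ is bisected in }U\}.
\]
An element of $T_\ell\setminus R_\ell$ either belongs to $T_{\ell+m}$ or is contained in an element of $U$. By \eqref{eq:subadd},
\begin{equation}\label{eq:diamond}
 b(T_\ell\setminus R_\ell)\le b(T_{\ell+m})+b(U).
\end{equation}
Recall that $b(T)\le\E(T)\lesssim\eta_T$. Proposition~\ref{prop:conc}, \eqref{eq:diamond}, and \eqref{eq:linear} therefore give sets $Q_\ell\subset T_\ell$ with $\#Q_\ell\le C_1n\,\#R_\ell$ and
\[
 \eta_{T_\ell}(T_\ell\setminus Q_\ell)\le C_2\big(q_{\rm lin}^m+\Lambda^{-1}+n^{-\gamma}\big)\eta_\ell,
\]
where $C_2$ is independent of $m$, $n$, and $\Lambda$. Fix these three numbers so that the factor on the right is at most $1-\theta$. Then $Q_\ell$ satisfies \eqref{eq:mark}, and hence
\[
 \#M_\ell\le C_{\rm mark}C_1n\,\#R_\ell\qquad(\ell\le k).
\]

A simplex never returns to the mesh after it has been bisected. It therefore belongs to $T_\ell\setminus T_{\ell+m}$ for at most $m$ values of $\ell$. Since $\#U-\#T_0$ simplices are bisected in $U$, we obtain
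\[
 \sum_{\ell\le k}\#R_\ell\le m(\#U-\#T_0).
\]
The closure estimate now gives
\[
 \#T_{k+1}-\#T_0\le C_{\rm cls}C_{\rm mark}C_1nm\,(\#U-\#T_0).
\]
For $C$ at least as large as this constant, the premise of \eqref{eq:instance} thus forces $\eta_k\le\Lambda b(U)$. The conclusion follows from $\E(T_k)\lesssim\eta_k$.
\end{proof}

The elementary inequality \eqref{eq:diamond} plays the role of the lower diamond estimate of \cite{DKS}. Combining the theorem with Section~\ref{sec:graded} gives our main result.

\begin{theorem}[Instance optimal AFEM in $W^{1,p}$]\label{thm:main}
Let Assumption~\ref{ass} hold, and let $r\ge1$, $0<\theta<1$, and $C_{\rm mark}\ge1$ be arbitrary. There are $\mu_0=\mu_0(\Omega,T_0,r,p)>0$ and $\varepsilon=\varepsilon(\Omega,T_0,r)>0$ such that the following holds if either
\begin{enumerate}
\item $\mu\le\mu_0$, or
\item $|p-2|<\varepsilon$ and $\mu$ is arbitrary, including $\mu=\infty$.
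\end{enumerate}
The algorithm satisfies the linear convergence estimate \eqref{eq:linear} and the instance optimality estimate \eqref{eq:instance}, with constants independent of $f$. Moreover, for every $\alpha>0$,
\begin{equation}\label{eq:rate}
 \sup_{\ell\ge0}(\#T_\ell-\#T_0+1)^\alpha\E(T_\ell)
 \le C^{1+\alpha}\sup_{N\ge0}\,(N+1)^\alpha\min_{\substack{U\in[T_0]\\\#U-\#T_0\le N}}b(U).
\end{equation}
\end{theorem}

\begin{proof}
The constants $K_p(T_\ell)$ are uniformly bounded, by Theorem~\ref{thm:stable} in case (i) and by \cite[Corollary~3.3]{G} in case (ii). Theorems~\ref{thm:known} and~\ref{thm:instance} give the first two assertions. For \eqref{eq:rate}, we may assume $\eta_\ell>0$, so that $\#T_{\ell+1}>\#T_\ell$. Let $N$ be the largest integer with $CN<\#T_{\ell+1}-\#T_0$. Then $\#T_\ell-\#T_0+1\le C(N+1)$, and \eqref{eq:instance} applies to every $U$ with at most $N$ added elements.
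\end{proof}

\begin{remark}[Unknown grading threshold]
It is not necessary to know $\mu_0$. Given a budget $N$, run the algorithm with $\mu=2^{-i}$ for $i=0,1,\ldots$, and keep from each run the last mesh with at most $2^{-i}N$ added elements. This is $T_0$ once $2^i>N$. Among these meshes select one with the smallest estimator. The equivalence $\eta_T\simeq\E(T)$ holds on all conforming meshes. Applying \eqref{eq:instance} to the first $i$ with $2^{-i}\le\mu_0$, we see that the selected mesh satisfies $\E(T)\le C\,b(U)$ whenever $\#U-\#T_0\le N/C$, after enlarging $C$.
\end{remark}

\section{Instability and divergence without grading}\label{sec:counter}

We show that case (ii) of Theorem~\ref{thm:main} does not extend to any fixed $p\ne2$ for all initial meshes. The mechanism is the stiffness of triangles with a large angle \cite{BA}. A thin sector of such triangles carries a discrete harmonic function that decays very slowly toward the vertex of the sector.

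\begin{theorem}[Failure on the full bisection family]\label{thm:counter}
There is a triangle $\Omega\subset\R^2$ with the following property. For every $r\ge1$ and $p\in(1,\infty)\setminus\{2\}$, it has an initial mesh of six triangles with matching labels such that, for $\mu=\infty$ and $C_{\rm mark}=3$, the following hold.
\begin{enumerate}
\item The constants $K_p(T)$ are unbounded on $\adm_\infty$.
\item If $p>2$, there are $f\in L^\infty(\Omega)$, $\theta_0>0$, and $\Lambda>1$ such that, for every $\theta\le\theta_0$, some run of the algorithm satisfies $\norm{\nabla u_\ell}_p^p\simeq\Lambda^\ell$. In particular, $\norm{\nabla(u-u_\ell)}_p\to\infty$.
\item If $p<2$, then for every $0<\theta<1$ the ratio $\eta_{\ell+1}/\eta_\ell$ is unbounded over all $f\in L^\infty(\Omega)$, all runs, and all levels. In particular, \eqref{eq:linear} fails for constants independent of $f$.
\end{enumerate}
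\end{theorem}

Since $\Omega$ is convex, Assumption~\ref{ass} holds for every $p$.

\subsection{Self-similar meshes}
Let $\kappa=2^{-1/2}$, $0<\delta<\frac14$, and $\Sigma(x_1,x_2)=\kappa(x_1,-x_2)$. Put
\[
 z_n=\Sigma^n(1,\delta),\qquad w_n=\Sigma^n(0,-1),\qquad z_*=(2,0),
\]
and let $\Omega$ be the triangle with vertices $w_0,w_1,z_*$. We list the endpoints of the refinement edge of a triangle first. Define
\[
 M_n=\{[0,z_n,z_{n+1}],\ [0,z_n,w_{n+1}],\ [0,w_n,z_{n+1}]\},
\]
and let $P_n=\Sigma^nP_0$ be the union of these three triangles. The mesh $T_0$ consists of $M_0$ and the \emph{outer} triangles $[w_1,z_*,z_0]$, $[z_1,z_*,z_0]$, and $[z_1,z_*,w_0]$. Each refinement edge lies on $\partial\Omega$ or is the refinement edge of both adjacent triangles, so the labels match.

We have $z_{n+2}=z_n/2$ and $w_{n+2}=w_n/2$. Bisecting the elements of $M_n$ therefore produces $M_{n+1}$ and the \emph{$n$th layer}
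\[
 [z_n,z_{n+1},z_{n+2}],\qquad[z_n,w_{n+1},z_{n+2}],\qquad[w_n,z_{n+1},w_{n+2}],
\]
and no closure is needed. Put $T_{n+1}=\refine_\infty(T_n,M_n)$ and $V_n=V_{T_n}$.

Let $\mathcal W$ be the space of functions in $H^1(P_0)$ that vanish on $\{x_1=0\}$ and lie in $\PP_r$ on each triangle of each layer. It is a Hilbert space under the Dirichlet form. Let $\mathcal H$ be the orthogonal complement of $\mathcal W_0=\mathcal W\cap H^1_0(P_0)$. A function in $\mathcal H$ is determined by its trace on $\partial P_0$, which is also the trace of a function in $V_0$. Hence $\dim\mathcal H\le3r$.

Define $\Theta v=v\circ\Sigma$ on $P_0$. The Dirichlet form in the plane is invariant under similarities, and $w\circ\Sigma^{-1}$, extended by zero, belongs to $\mathcal W_0$ whenever $w$ does. Thus $\Theta$ maps $\mathcal H$ into itself, and
\begin{equation}\label{eq:Theta}
 \norm{\nabla\Theta^nv}_{2,P_0}=\norm{\nabla v}_{2,P_n}.
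\end{equation}
The right side tends to zero, so all eigenvalues of $\Theta|_{\mathcal H}$ lie in the open unit disc.

\begin{lemma}[A slowly decaying mode]\label{lem:mode}
The spectral radius of $\Theta|_{\mathcal H}$ tends to $1$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Constants in this proof are independent of $\delta$. Let $N=\lceil\delta^{-1/2}\rceil$. Consider the piecewise affine function in $V_N$ with value $1$ at $z_0$ and values $1-(i-1)/N$ at $z_i$ for $1\le i\le N+1$. On each of the $N+1$ thin triangles between the two rays through the points $z_i$, it varies by at most $2/N$ and has energy $\lesssim N^{-2}\delta^{-1}$. The other $2N+2$ triangles in $P_0$ have angles bounded below, and each contributes $\lesssim1$. Let $v\in\mathcal H$ be the orthogonal projection of its restriction to $P_0$. Then $v=1$ on the segment $[z_0,z_1]$, and
\[
 \norm{\nabla v}_{2,P_0}^2\lesssim N+(N\delta)^{-1}\lesssim\delta^{-1/2}.
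\]

Put $\hat v(x_1,x_2)=v(x_1,\delta x_2)$. This stretching turns $[z_i,z_{i+1},z_{i+2}]$ into a triangle $D_i$ independent of $\delta$, and
\[
 \norm{\partial_2\hat v}_{2,D_i}^2\le\delta\norm{\nabla v}_{2,P_0}^2\longrightarrow0.
\]
The image $e_i$ of $[z_i,z_{i+1}]$ is not vertical, so $\norm{\partial_2g}_{2,D_i}+\norm g_{\infty,e_i}$ is a norm on polynomials $g\in\PP_r$. Since $\hat v=1$ on $e_0$ and $e_{i+1}\subset D_i$, induction shows that $\hat v\to1$ uniformly on each $D_i$. In particular, $v(z_i)\to1$ for each fixed $i$.

Let $\pi(t)=\sum_ia_it^i$ be the monic characteristic polynomial of $\Theta|_{\mathcal H}$. Its degree is at most $3r$, and $|a_i|\le2^{3r}$. Evaluating $\pi(\Theta)v=0$ at $z_0$ gives $\sum_ia_iv(z_i)=0$. Hence $\pi(1)=\sum_ia_i(1-v(z_i))\to0$, and some root of $\pi$ tends to $1$.
\end{proof}

\subsection{Growth of the Galerkin solutions}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
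Fix $\delta$ so that the spectral radius $t$ of $\Theta|_{\mathcal H}$ satisfies $\kappa^{|1-2/p|}<t<1$. Then $t>\kappa$. From now on, constants may depend on $\delta$, but not on $n$. There is a real invariant subspace of dimension one or two on which $\Theta/t$ is similar to an isometry. For a nonzero $\phi$ in this subspace, \eqref{eq:Theta} gives
\begin{equation}\label{eq:phi}
 \norm{\nabla\phi}_{2,P_n}\simeq t^n.
\end{equation}
Extend $\phi$ to the outer triangles by a function in $V_0$ with the same trace on $\partial P_0$.

Let $\mathcal V$ consist of the functions in $H^1_0(\Omega)$ that lie in $\PP_r$ on the outer triangles and on all layer triangles. Since $\phi|_{P_0}\in\mathcal H$, the value $a(\phi,w)$ for $w\in\mathcal V$ depends only on the restriction of $w$ to the outer triangles. So there is a piecewise polynomial $f_*$, supported on the outer triangles, with
\[
 a(\phi,w)=\int_\Omega f_*w\qquad(w\in\mathcal V).
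\]
As $V_n\subset\mathcal V$, the Galerkin solution $u_n^*\in V_n$ for the load $f_*$ is the Ritz projection of $\phi$.

We claim that
\begin{equation}\label{eq:claim}
 \norm{\nabla(\phi-u_n^*)}_2\simeq t^n,\qquad
 \norm{\nabla u_n^*}_{2,P_i}\lesssim t^i\quad(i\le n),\qquad
 \sum_{\tau\in M_n}j_2(\tau,u_n^*)^2\gtrsim t^{2n}.
\end{equation}
Fix a linear map $E:\mathcal H\to V_0|_{P_0}$ that preserves traces on $\partial P_0$. Let $\phi_n\in V_n$ equal $\phi$ outside $P_n$ and $(E\Theta^n\phi)\circ\Sigma^{-n}$ on $P_n$. Then
\[
 \norm{\nabla(\phi-u_n^*)}_2\le\norm{\nabla(\phi-\phi_n)}_2\lesssim t^n,
\]
which together with \eqref{eq:phi} gives the second estimate in \eqref{eq:claim}. Since $u_n^*$ is polynomial on the three triangles of $P_n$, we also have $\norm{\nabla u_n^*}_{2,P_{n+k}}\lesssim\kappa^kt^n$. Comparing this with \eqref{eq:phi} for one large fixed $k$, and using $t>\kappa$, gives the lower bound in the first estimate. Finally, $\phi-\phi_n\in\mathcal V\cap H^1_0(P_n)$, so $a(\phi,\phi-\phi_n)=0$. Galerkin orthogonality, integration by parts, and the scaled trace and Friedrichs inequalities on $P_n$ give
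\begin{equation}\label{eq:residual}
 t^{2n}\lesssim a(\phi-u_n^*,\phi-\phi_n)=-a(u_n^*,\phi-\phi_n)
 \lesssim t^n\Big(\sum_{\tau\in M_n}j_2(\tau,u_n^*)^2\Big)^{1/2}.
\end{equation}
This proves \eqref{eq:claim}.

Let $p>2$, $f=f_*$, and $\Lambda=\kappa^{2-p}t^p>1$. The elements of the $i$th layer have size $\simeq\kappa^i$, and $f_*=0$ on $P_0$. Hence \eqref{eq:claim}, \eqref{eq:j}, and inverse estimates give
\[
 \Lambda^n\lesssim\eta_{T_n}(M_n)\lesssim\norm{\nabla u_n^*}_p^p\lesssim\sum_{i\le n}\Lambda^i\lesssim\Lambda^n,
 \qquad
 \eta_{T_n}\lesssim\norm{f_*}_p^p+\norm{\nabla u_n^*}_p^p\lesssim\Lambda^n.
\]
Thus $\eta_{T_n}(M_n)\ge\theta_0\eta_{T_n}$ for all $n$, with some $\theta_0>0$. Since $\#M_n=3$, the sequence $(T_n)$ is a run of the algorithm for every $\theta\le\theta_0$. This proves (ii). As $u_n^*=S_{T_n}\nabla u$ with $u\in X_p$, it also proves (i) for $p>2$. The condition on $t$ is the same for $p$ and $p'$, and $K_p=K_{p'}$, so (i) holds for $p<2$ as well.

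Now let $p<2$. By Pythagoras' identity and \eqref{eq:claim}, we have $\norm{\nabla(u_{n+k}^*-u_n^*)}_2\gtrsim t^n$ for a large fixed $k$. So $\norm{\nabla(u_{n+1}^*-u_n^*)}_2\gtrsim t^n$ for infinitely many $n$. For such $n$, let $f$ be $u_{n+1}^*|_{P_n}$ minus its $L^2(P_n)$ projection onto $V_n|_{P_n}$, extended by zero. If $\Pi$ is Lagrange interpolation on $T_n$, then $u_{n+1}^*-\Pi u_{n+1}^*$ vanishes outside $P_n$ and equals $f-\Pi f$ on $P_n$. Since $u_n^*$ is the best approximation to $u_{n+1}^*$ from $V_n$, an inverse estimate gives
\[
 t^n\lesssim\norm{\nabla(u_{n+1}^*-\Pi u_{n+1}^*)}_2\lesssim\kappa^{-n}\norm f_2.
\]
For the load $f$, we have $u_\ell=0$ for $\ell\le n$, and $M_\ell$ carries the entire estimator. Thus $T_0,\ldots,T_{n+1}$ is the beginning of a run for every $\theta$, and $\eta_n^{1/p}\simeq\kappa^{2n/p}\norm f_2$. On the other hand,
\[
 \norm{\nabla u_{n+1}}_p\gtrsim\int_\Omega f_*u_{n+1}=a(u_{n+1}^*,u_{n+1})=\int_\Omega fu_{n+1}^*=\norm f_2^2
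 \gtrsim\big(t\kappa^{1-2/p}\big)^n\eta_n^{1/p}.
\]
Because $u_n=0$, the equivalence in \eqref{eq:eff} bounds the left side by a constant times $\eta_n^{1/p}+\eta_{n+1}^{1/p}$. Since $t\kappa^{1-2/p}>1$, assertion (iii) follows.
\end{proof}

\begin{remark}[Marked sets of exactly minimal size]
For $r=1$, assertion (ii) also holds with $C_{\rm mark}=1$. Mark only the thin triangle $[0,z_n,z_{n+1}]$ at level $n$. The closure then produces the same meshes, except that each boundary vertex $w_i$ is inserted one step later, which does not change the spaces $V_n$. The only residuals in \eqref{eq:residual} are the jumps across the two interior edges of $P_n$, and both are edges of the marked triangle. Its indicator is therefore $\gtrsim\Lambda^n$.
\end{remark}

\section{Conclusions and open questions}

With a mild grading, D\"orfler marking is instance optimal in $W^{1,p}$ for every marking fraction and throughout the range of continuous well-posedness. Near $p=2$ the grading is unnecessary. For any fixed $p\ne2$, the full bisection family can be unstable.

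Three questions about the ungraded method remain open. For $p<2$, we have disproved stability and uniform linear convergence, but not optimality. For $p>2$, the divergent run uses the freedom in the choice of the marked set, and we do not know whether divergence can occur when the largest indicators are always marked first. Finally, the initial mesh in Theorem~\ref{thm:counter} becomes more distorted as $p\to2$, and the theorem does not decide the range of stability for particular initial meshes, such as those made of right isosceles triangles.

\appendix
\section{The closure estimate for graded bisection}\label{app:closure}

We prove Proposition~\ref{prop:closure} for $\mu<\infty$, following the counting argument of \cite{BDD,St08}. Constants here may depend on $\mu$. We use \cite[Theorems~5.1 and~5.2]{St08}: if an element $\tau$ of a conforming mesh is bisected with conforming closure, then every simplex $\sigma$ bisected in the process satisfies
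\begin{equation}\label{eq:chain}
 \lambda_\sigma\ge\lambda_\tau,\qquad\dist(\sigma,\tau)\le D\lambda_\sigma,
\end{equation}
with $D=D(T_0)$. We enlarge $D$ so that $\diam\sigma\le D\lambda_\sigma$ for all simplices.

\begin{lemma}[Reach of one refinement]\label{lem:reach}
Let $T\in\adm_\mu$, and let $\sigma$ be bisected during $\refine_\mu(T,M)$. There is $\tau\in M$ with $\lambda_\sigma\ge\lambda_\tau$ and $\dist(\sigma,\tau)\le D'\lambda_\sigma$, where $D'=(3D+\mu^{-1})/(1-2^{-1/d})$.
\end{lemma}

\begin{proof}
We argue by induction on the order of the bisections. For the marked elements and their closures, the assertion is \eqref{eq:chain}. Suppose that $\sigma$ is bisected in the closure of $\tau_2$, where
\[
 \lambda_{\tau_2}>2^{1/d}\lambda_{\tau_1}+\mu\dist(\tau_1,\tau_2)
\]
for two elements of the current mesh. Then $\tau_1\notin T$, since otherwise $\tau_1$ and the element of $T$ containing $\tau_2$ would violate \eqref{eq:grading}. So the parent $\sigma_1$ of $\tau_1$ was bisected earlier in the call, and by induction it has an associated $\tau\in M$. We have $\lambda_{\tau_2}>\lambda_{\sigma_1}$, and therefore $\lambda_\sigma\ge\lambda_{\tau_2}\ge2^{1/d}\lambda_{\sigma_1}\ge\lambda_\tau$. Passing from $\sigma$ through $\tau_2$ and $\sigma_1$ to $\tau$, we obtain
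\[
 \dist(\sigma,\tau)\le D\lambda_\sigma+(D+\mu^{-1})\lambda_{\tau_2}+(D+D')\lambda_{\sigma_1}\le D'\lambda_\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closure}]
By the lemma, a call bisects only simplices of bounded generation. It therefore terminates, and its output satisfies \eqref{eq:grading}.

Let $\mathcal M=\bigcup_{j<\ell}M_j$, and let $\sigma$ be bisected in $T_\ell$. Choose $\tau_0\in\mathcal M$ associated with $\sigma$ by Lemma~\ref{lem:reach}. As long as $\tau_i\notin T_0$, let $\tau_{i+1}\in\mathcal M$ be associated with the parent of $\tau_i$. It was marked at an earlier level than $\tau_i$, so the $\tau_i$ are distinct, and the sequence ends at an element of $T_0$. Moreover,
\[
 \lambda_{\tau_{i+1}}\le2^{1/d}\lambda_{\tau_i},\qquad\dist(\tau_i,\tau_{i+1})\lesssim\lambda_{\tau_i}.
\]
The last element has $\lambda=1\ge\lambda_\sigma$, so there is a first index $k$ with $\sum_{i\le k}\lambda_{\tau_i}\ge\lambda_\sigma$. For $i\le k$ we then have $\lambda_{\tau_i}\le\lambda_\sigma$ and
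\[
 \dist(\sigma,\tau_i)\lesssim\lambda_\sigma+\sum_{i'<i}\lambda_{\tau_{i'}}\le2\lambda_\sigma.
\]
Hence, for a fixed constant $D''$,
\[
 1\le\sum\Big\{\frac{\lambda_\tau}{\lambda_\sigma}:\ \tau\in\mathcal M,\ \lambda_\tau\le\lambda_\sigma,\ \dist(\sigma,\tau)\le D''\lambda_\sigma\Big\}.
\]
Sum this over the $\#T_\ell-\#T_0$ simplices $\sigma$. For a fixed $\tau$, only boundedly many $\sigma$ of each generation occur, so $\tau$ contributes at most a constant times $\sum_{i\ge0}2^{-i/d}$. This proves \eqref{eq:closure}.
\end{proof}

\end{document}
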